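\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\smin}{\smallsetminus}

\title[Cosmetic crossings of positive knots]
{Spanning trees and the cosmetic crossing conjecture for positive knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cosmetic crossing conjecture asserts that a crossing change which
preserves the type of a knot is nugatory. We prove it for all positive
knots. More generally, we show that a positive knot is changed by every
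non-trivial twisting of linking number zero, on any number of strands. The
proof uses spanning trees and independent weights in characteristic $2$, an
idea taken from the work of D.~Kriz and I.~Kriz. We also work out some
examples.
\end{abstract}

\maketitle

\section{Introduction}

A conjecture of X.-S.~Lin \cite[Problem 1.58]{kirby}, known as the cosmetic
crossing conjecture, says that a crossing change can preserve the type of a
knot only for the obvious reason. It has been proved for the unknot
\cite{st2}, for two-bridge knots \cite{torisu}, for fibered knots
\cite{kalf}, and for genus one knots with non-trivial Alexander polynomial
\cite{ito}. Knot homology theories have supplied further cases. Wang
\cite{wang1} treated crossings whose oriented resolution is a split link.
Lidman and Moore \cite{lm} treated knots whose branched double cover is an
$L$-space, under a condition on its first homology, and Boninger \cite{bon1}
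treated special alternating knots.

Very recently, Lee \cite{lee} proved the conjecture for all knots whose
branched double cover is an $L$-space, and hence for all alternating knots.
This leaves open the case of positive knots, that is, knots having a diagram
with only positive crossings. Indeed, the branched double cover of a positive
knot can be an $L$-space only if the symmetrized Seifert form of a minimal
genus Seifert surface is definite \cite{bbg}.

Our aim is to settle this case. We prove that no positive knot admits a
cosmetic crossing change, or a cosmetic generalized crossing change of any
order. In fact, we allow twisting on any number of strands, provided that the
linking number is zero. In that generality, Kouno, Motegi and Shibuya
\cite{kms} showed that only finitely many orders of twisting along a given
circle can return the original knot. The conjecture for arbitrary knots is
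not settled here.

The method comes from the paper \cite{kk} of D.~Kriz and I.~Kriz on the
spanning tree cohomology of Baldwin, Ozsv\'ath and Szab\'o. There one works
in characteristic $2$, with generators indexed by spanning trees, and with
algebraically independent weights. The weights make invertible certain maps
which would otherwise vanish, they can be moved by changes of variables, and
they make the complex of a split link acyclic. We do not use the cohomology
of \cite{kk} itself, but we use each of these three features in the sutured
Floer homology of the complement of a Seifert surface. The other closest
sources are the descriptions of this homology for special alternating links
by Juh\'asz, K\'alm\'an and Rasmussen \cite{jkr} and by K\'alm\'an and
Mathews \cite{km}, and the detection of non-separating spheres by twisted
coefficients, which goes back to Ni \cite{ni1}.

In Section \ref{sprelim}, we state the main result and list the facts we
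quote about sutured Floer homology. Section \ref{sfund} contains a
fundamental lemma, which says that a certain weighted evaluation map is
injective. It is proved there for one Seifert surface, and in Section
\ref{schange} for all those of minimal genus. In Section \ref{stwist} we
study twisting and prove the main result. Section \ref{scomp} contains
examples.

\section{Preliminaries, and the main result}
\label{sprelim}

A {\em twisting circle} for a knot $K\subset S^3$ is an unknot
$C\subset S^3\smin K$ whose linking number with $K$ is $0$. It is
{\em trivial} if it bounds a disk disjoint from $K$. Surgery on $C$ with
coefficient $1/n$ turns $K$ into a knot $K_n\subset S^3$, by inserting $n$
left-handed full twists into the strands which pass through a disk bounded by
$C$. When there are two strands, this is a {\em generalized crossing change}
of order $n$, and it is called {\em nugatory} if $C$ is trivial. Changing a
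negative crossing to a positive one is the case $n=1$.

Write $g(K)$ for the genus of $K$, and put
$$r(K)=\dim_{\F_2}\HFK(K,g(K)).$$

\begin{theorem}
\label{tmain}
Let $K$ be a positive knot, let $C$ be a non-trivial twisting circle for $K$,
and let $n\geq 1$. Then either $g(K_n)>g(K)$, or
$$g(K_n)=g(K)\quad\text{and}\quad r(K_n)\geq r(K)+n.$$
\end{theorem}

\begin{corollary}
\label{cmain}
Let $K$ and $C$ be as in Theorem \ref{tmain}, and let $n\neq 0$. If $K_n$ is
also positive, then the Alexander polynomials of $K$ and $K_n$ differ in
degree or in the absolute value of the leading coefficient. In particular,
$K_n$ is never isotopic to $K$, even as an unoriented knot, and positive
knots satisfy the cosmetic crossing conjecture and its generalization to all
orders.
\end{corollary}

We now fix notation. For a balanced sutured manifold $(N,\gamma)$, put
$$V(N)=SFH(-N,-\gamma;\F_2).$$
This is a direct sum over the relative $\Spinc$ structures on $N$, which form
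a torsor over $H_1(N)$. An element of a single summand is called
{\em homogeneous}. For a connected Seifert surface $S$ of a link, let
$H_S\cong S\times[-1,1]$ be a regular neighborhood, and let $M_S$ be the
closure of its complement, with suture $\partial S\times\{0\}$. Then
$H_1(M_S)\cong H^1(S)$ is free, and $H_2(M_S)=0$. We quote the following
facts.

\begin{enumerate}
\item[(S1)] If $\partial S$ is a knot $K$, then
$\dim V(M_S)=\dim\HFK(K,g(S))$. This is non-zero exactly when $g(S)=g(K)$
\cite{j2}.

\item[(S2)] The number $\dim V(M_S)$ is multiplicative under Murasugi sums.
Also, if $S$ and $S'$ are minimal genus Seifert surfaces of a knot with
disjoint interiors, and $S'$ cuts $M_S$ into sutured manifolds $N_1$ and
$N_2$, then $\dim V(M_S)=\dim V(N_1)\cdot\dim V(N_2)$. (See
\cite[Section 8]{j2}. Both statements originate with Ni.)

\item[(S3)] If the Seifert matrix of $S$ has determinant $\pm a$ with $a>0$,
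then at least $a$ summands of $V(M_S)$ are non-zero. Indeed, $H_1(M_S,R_-)$
has order $a$, and by \cite{fjr}, the image of the graded Euler
characteristic in its group ring is, up to sign, the sum of all the group
elements.
\end{enumerate}

We also need the contact classes and gluing maps of Honda, Kazez and Mati\'c
\cite{hkm1,hkm2}. A contact structure $\xi$ on $N$, with convex boundary
divided by $\gamma$, has a class $EH(\xi)\in V(N)$. It is homogeneous, and
lies in the $\Spinc$ structure of $\xi$. Suppose $N$ lies in the interior of
$N'$, and every component of $N'\smin N$ meets $\partial N'$. Then a contact
structure on the closure of $N'\smin N$, compatible with the sutures, gives a
map $V(N)\to V(N')$. These maps respect composition and contact classes.

The case we use most is the following. Let $\ell\subset\partial N$ be a
simple closed curve which crosses $\gamma$ twice, so that it consists of arcs
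$\ell_\pm\subset R_\pm$. Let $N'$ be obtained by attaching a contact
$2$-handle along $\ell$. Juh\'asz and Zemke \cite{jz} describe the gluing map
in this way. Take an admissible diagram $(\Sigma,\alpha,\beta)$ of $N$, in
which $R_-$ and $R_+$ are obtained by compressing $\alpha$ and $\beta$,
respectively. Draw $\ell_-$ in $\Sigma\smin\alpha$ and $\ell_+$ in
$\Sigma\smin\beta$, and attach a band to $\partial\Sigma$ at their common
endpoints. Close up $\ell_-$ to a new $\alpha$-curve and $\ell_+$ to a new
$\beta$-curve, which cross at one point $\theta$ in the band. The gluing map
is then induced by the chain map
\begin{equation}
\label{ehandle}
x\mapsto x\times\theta,
\end{equation}
which identifies the old complex with a subcomplex of the new one. The sign
of the crossing is prescribed: seen from the band, the new $\beta$-curve
enters $\Sigma$ on a prescribed side of the new $\alpha$-curve, the same at
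both feet. We will not need to know which side. Note that \eqref{ehandle}
takes homogeneous elements to homogeneous elements.

The handlebody $H_S$ has a unique tight contact structure with dividing set
$\partial S\times\{0\}$. Remove a Darboux ball from its interior. The rest,
together with $M_S$, is a ball $B$ with one suture, and so we get a gluing
map
$$\eps_S:V(M_S)\to V(B)=\F_2.$$
If $a_1,a_2,\dots$ are disjoint arcs which cut $S$ into a disk, then $\eps_S$
is the composition of the maps \eqref{ehandle} for the curves
$\partial(a_k\times[-1,1])$.

Now we put in weights. Write $\F_2[H_1(M_S)]$ as a ring of Laurent
polynomials in independent variables, with $u^h$ the monomial of a class $h$.
Fix a relative $\Spinc$ structure $s_0$, and define
\begin{equation}
\label{eeval}
E_S:V(M_S)\to\F_2[H_1(M_S)],\qquad
E_S(x)=\sum_s\eps_S(x_s)\,u^{s-s_0},
\end{equation}
where the $x_s$ are the homogeneous components of $x$. We will be interested
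in the condition
\begin{equation}
\label{cinj}
\text{$E_S$ is injective.}\tag{I}
\end{equation}
Equivalently, $\eps_S(x)=1$ for every non-zero homogeneous $x$. In
particular, each summand of $V(M_S)$ then has dimension at most $1$.

\medskip\noindent
{\bf Comment:} If all the variables are set equal to $1$, then $E_S$ becomes
$\eps_S$, which has rank at most $1$. It is the independence of the weights
which allows the Floer homology of $S^3$ to see all of $V(M_S)$.

\section{The fundamental lemma}
\label{sfund}

\begin{lemma}
\label{lfund}
{\rm (The Fundamental Lemma.)} Let $K$ be a positive knot. Then its Alexander
polynomial has degree $2g(K)$ and leading coefficient $\pm r(K)$, and every
minimal genus Seifert surface of $K$ satisfies \eqref{cinj}.
\end{lemma}

In this section, we prove the first assertion, and we verify \eqref{cinj} for
the surface given by Seifert's algorithm.

Call a tight contact structure $\xi$ on $S^3$ {\em adapted} to $S$ if there
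is a spine $\Lambda\subset S$ along which $\xi=TS$ as oriented plane fields.
Thus $\Lambda$ is a Legendrian graph, and $S$ is isotopic to its ribbon. A
trivialization of $\xi$ over $S^3$, which is unique up to homotopy,
determines a homotopy class of trivializations of $TS$. We call this the
{\em framing} of $S$ induced by $\xi$.

After an isotopy, $H_S$ is a standard neighborhood of $\Lambda$, with convex
boundary divided by $\partial S\times\{0\}$. The class
$x_\xi=EH(\xi|_{M_S})$ is then defined and homogeneous, and
\begin{equation}
\label{eone}
\eps_S(x_\xi)=EH(\xi|_B)=1.
\end{equation}
For two adapted structures, the difference of the framings lies in $H^1(S)$.
Under the isomorphism
$H^1(S)\cong H^2(S^3,H_S)\cong H^2(M_S,\partial M_S)$, it corresponds, up to
sign, to the difference of the relative Euler classes on $M_S$. Therefore,
\begin{equation}
\label{edist}
\parbox{4in}{adapted structures with different framings give classes $x_\xi$
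in different summands of $V(M_S)$.}
\end{equation}

We produce adapted structures from spanning trees. Let $G\subset S^2$ be a
connected bipartite plane graph, with black and white vertices. Let $S_G$ be
the surface consisting of a disk in $S^2$ at each vertex and a band with a
left-handed half twist along each edge. These are exactly the surfaces which
Seifert's algorithm gives for connected special positive diagrams.

Form a second plane graph $\widehat G$. Its vertices are the black vertices
of $G$ and one point in each face $f$ of $G$. The point in $f$ is joined to
each black corner of $f$. For a spanning tree $T$ of $\widehat G$, let
$d_T(f)$ be the valence in $T$ of the point in $f$. Assign independent
variables $u_f$ to the faces, and give $T$ the weight
\begin{equation}
\label{eweight}
\prod_f u_f^{\,d_T(f)}.
\end{equation}
Let $h(G)$ be the number of different monomials \eqref{eweight}. (The vectors
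$(d_T(f)-1)_f$ are called hypertrees in \cite{jkr}.) By \cite{jkr},
\begin{equation}
\label{ejkr}
\dim V(M_{S_G})=h(G)=|\det(\text{Seifert matrix of }S_G)|.
\end{equation}

The next lemma is a form of the construction of K\'alm\'an and Mathews
\cite{km}. We include a proof because we need the spine.

\begin{lemma}
\label{ltrees}
Every spanning tree $T$ of $\widehat G$ gives a contact structure $\xi_T$
adapted to $S_G$, with spine $G$. Trees with different weights
\eqref{eweight} give different framings.
\end{lemma}

\begin{proof}
Draw $\widehat G$ together with its dual graph, whose vertices are the white
vertices of $G$. The two graphs cut $S^2$ into quadrilaterals, and each edge
of $G$ is a diagonal of one of them. Take a vector field on $S^2$ with a
radial source at each vertex of $\widehat G$, a radial sink at each white
vertex, and a saddle wherever an edge of $\widehat G$ crosses its dual. Let
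it flow across each quadrilateral from the source to the sink, with the edges
of $G$ as trajectories.

Modify the field near the saddles only, so that its divergence is positive at
the saddles on $T$ and negative at the others. We get a Morse--Smale
foliation without closed leaves. It is divided by the boundary of a
neighborhood of $T$, which is a single circle. Giroux's flexibility theorem
\cite{giroux}, applied to a convex sphere in the standard contact $S^3$,
shows that it is the characteristic foliation on $S^2$ of a tight contact
structure $\xi_T$. Since the foliation determines the germ of the contact
structure, we may assume that all the $\xi_T$ agree near $G$.

The graph $G$ is Legendrian. An edge crosses the dividing set once, so along
it $\xi_T$ passes from $TS^2$ to $-TS^2$ by a left-handed half turn. Hence
the ribbon of $G$ is $S_G$.

The vector field is a section of $\xi_T|_{S^2}$, and it is independent of $T$
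near $G$. If a face $f$ has $m_f$ black corners, then its interior contains
one positive source, $d_T(f)$ positive saddles and $m_f-d_T(f)$ negative
saddles. The signed number of zeros of the section there is $1+m_f-2d_T(f)$.
So the difference of the framings induced by $\xi_T$ and $\xi_{T'}$ takes the
value $\pm2(d_T(f)-d_{T'}(f))$ on $\partial f$.
\end{proof}

Rudolph \cite{rudolph} showed that Murasugi sums preserve quasipositivity. We
need a version which keeps track of framings.

\begin{lemma}
\label{lsum}
Let $S$ be a Murasugi sum of $S_1$ and $S_2$. Suppose that $\xi_i$ is adapted
to $S_i$ with spine $\Lambda_i$, and that the summing polygon is a
neighborhood in $S_i$ of a vertex $v$ of $\Lambda_i$. Then there is a contact
structure adapted to $S$, with spine $\Lambda_1\cup_v\Lambda_2$, whose
framing restricts on $S_i$ to the framing induced by $\xi_i$.
\end{lemma}

\begin{proof}
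Say that $S_1$ lies on the positive side of the polygon. In each of the two
copies of $S^3$, take coordinates centered at $v$ in which the contact form
is $dz+\rho^2d\phi$. By a small Legendrian isotopy of the edges, we may
assume that near $v$ they are rays in the plane $z=0$. We may choose their
directions freely, subject to their cyclic order. Choose them so that the
rays of $\Lambda_1$ and $\Lambda_2$ are distinct, and are interleaved as the
Murasugi sum prescribes.

Let $D$ be a small round disk about $v$ in the plane $z=0$. In the first
copy, take a small rotationally symmetric convex ball
$B_1\subset\{z\leq0\}$, with a flat bottom, which meets $z=0$ exactly in $D$.
In the second copy, take its reflection $B_2\subset\{z\geq0\}$, and let
$B_2^c$ be the closure of its complement. The characteristic foliations of
$\partial B_1$ and $\partial B_2^c$ are rotationally symmetric, and all their
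leaves run from a radial source at $v$ to a radial sink. Hence there is a
diffeomorphism $\partial B_2^c\to\partial B_1$ which matches the foliations
and is the identity on $D$.

By Eliashberg's uniqueness theorem for tight balls \cite{eliash}, this
diffeomorphism extends to a contactomorphism $B_2^c\to B_1$. The union of
$\Lambda_1$ with the image of $\Lambda_2$ is a Legendrian graph whose ribbon
is $S$. The statement on framings follows because each $\Lambda_i$ lies in a
ball, over which a trivialization is unique up to homotopy.
\end{proof}

\begin{proposition}
\label{pcanon}
Let $S$ be the surface obtained by Seifert's algorithm from a positive
diagram of a knot $K$. Then $S$ has minimal genus, its Seifert matrix has
determinant $\pm r(K)$, and it satisfies \eqref{cinj}.
\end{proposition}

\begin{proof}
The surface $S$ is an iterated Murasugi sum, along Seifert disks, of surfaces
$S_{G_1},\dots,S_{G_k}$ (see \cite{crom}). Put $h=\prod_i h(G_i)$. The
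Seifert matrix of a Murasugi sum is block triangular. So by (S2) and
\eqref{ejkr}, both $\dim V(M_S)$ and the absolute value of the determinant
are equal to $h$. The first two assertions now follow from (S1).

Lemmas \ref{ltrees} and \ref{lsum} give $h$ adapted contact structures with
pairwise different framings. By \eqref{eone} and \eqref{edist}, the map $E_S$
sends their classes to $h$ different monomials. Hence it has rank
$h=\dim V(M_S)$.
\end{proof}

\section{Changing the Seifert surface}
\label{schange}

A twisting circle need not be disjoint from the surface of Proposition
\ref{pcanon}, even after an isotopy. We must therefore carry the condition
\eqref{cinj} from one surface to another. The following statement refines the
second half of (S2).

\begin{proposition}
\label{pchange}
Let $S$ and $S'$ be minimal genus Seifert surfaces of a knot $K$, with
disjoint interiors. Then there are a balanced sutured manifold $N$ and
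isomorphisms
$$\Phi:V(N)\to V(M_S),\qquad \Phi':V(N)\to V(M_{S'})$$
which take homogeneous elements to homogeneous elements, and satisfy
\begin{equation}
\label{etrace}
\eps_S\Phi=\eps_{S'}\Phi'.
\end{equation}
\end{proposition}

\begin{proof}
Put $g=g(K)$ and $I=[-1,1]$. We may assume $g\geq1$.

\medskip\noindent
{\bf The construction:} Let $F$ be the closed surface $S\cup S'$. Removing
the interior of a collar $F\times I$ from $S^3$ leaves the two sutured
manifolds $N_1$ and $N_2$ of (S2). Their sutures are $K\times\{-1\}$ and
$K\times\{1\}$, and we label them so that
$$R_+(N_1)=S'\times\{-1\},\qquad R_-(N_1)=S\times\{-1\},$$
$$R_-(N_2)=S'\times\{1\},\qquad R_+(N_2)=S\times\{1\}.$$
Let $D\subset F$ be a small disk which meets $K$ in a diameter, and put
$$N=N_1\cup(D\times I)\cup N_2.$$
The annulus $\partial D\times I$ consists of a rectangle over $S$ and a
rectangle over $S'$. Join the two sutures by one diagonal in each rectangle,
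both turning the same way around $D$. There are two choices of direction, and
we will select one below. In either case, $D\times I$ is a product
$1$-handle, so $V(N)=V(N_1)\otimes V(N_2)$.

Choose disjoint arcs $a_1,\dots,a_{2g}$ with endpoints on $\partial D$ which
cut $S\smin D$ into a disk. Choose arcs $a'_1,\dots,a'_{2g}$ in $S'\smin D$
in the same way. The $4g$ curves $\partial(a_k\times I)$ and
$\partial(a'_k\times I)$ on $\partial N$ are disjoint, and each of them
crosses the suture twice.

Attach contact $2$-handles along the curves $\partial(a'_k\times I)$, with
cores $a'_k\times I$. The complement of the result is $S^\flat\times I$,
where $S^\flat$ is the union of $S\smin D$ and the disk $P$ obtained by
cutting $S'\smin D$ along the $a'_k$. The surface $S^\flat$ is isotopic to
$S$. The new suture consists of the diagonal over $S$, together with a single
arc in the disk $\partial(S^\flat\times I)\cap(P\times I)$. An isotopy
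supported in that disk therefore turns it into a core of
$\partial S^\flat\times I$. So the new sutured manifold is $M_S$, and we let
$\Phi$ be the gluing map.

The isotopy does not affect the curves $\partial(a_k\times I)$. Hence
attaching contact $2$-handles along them induces $\eps_S$. Define $\Phi'$ by
attaching the two families of handles in the opposite order. Both sides of
\eqref{etrace} are then the gluing map for all $4g$ handles. The maps $\Phi$
and $\Phi'$ preserve homogeneity by \eqref{ehandle}. By (S2), it remains to
prove that they are injective.

\medskip\noindent
{\bf The diagram:} Take admissible diagrams $(\Sigma_i,\alpha^i,\beta^i)$ of
$N_i$. A diagram of $N$ is obtained by joining $\Sigma_1$, on the left, to
$\Sigma_2$, on the right, by a horizontal strip. The long edges of the strip
are the two diagonals chosen above.

Consider the handles which define $\Phi$. Their bands are attached at points
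$p_1,\dots,p_{4g}$, numbered from left to right, on one long edge. The new
curves $\beta'_k$ go from these points to the left, and follow the arcs
$a'_k\times\{-1\}$ in $\Sigma_1\smin\beta^1$. The new curves $\alpha'_k$ go
to the right, and follow the arcs $a'_k\times\{1\}$ in
$\Sigma_2\smin\alpha^2$. Inside the strip, space the $p_i$ equally, and draw
the curves leaving them as rays at $45^\circ$ to the edge. The $\alpha'$-ray
from $p_i$ meets the $\beta'$-ray from $p_j$ exactly when $i<j$. Give this
point the {\em height} $j-i$. In the $k$-th band, $\alpha'_k$ and $\beta'_k$
cross at one point $\theta_k$, to which we give height $0$.

The crossings $\theta_k$ have the sign required in \eqref{ehandle} for
exactly one of the two long edges. Reversing the direction of the diagonals
moves the $p_i$ to the other edge, so we can choose the direction to get the
required sign. For $\Phi'$, the bands are attached to the opposite edge, the
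new $\alpha$-curves go to the left, and the new $\beta$-curves go to the
right. In the strip, this is the same picture rotated by $180^\circ$. Thus
our choice gives the required sign for $\Phi'$ as well, and it suffices to
treat $\Phi$.

We make one further adjustment. The arcs $a'_k$ cut $S'\smin D$ into a disk
whose boundary contains part of the suture. So we can push a finger from each
side of each arc $\beta'_k\cap\Sigma_1$ to a point near $\partial\Sigma_1$,
without crossing any $\beta$-curve. Do the same to the arcs
$\alpha'_k\cap\Sigma_2$. Now each side of each of these arcs is somewhere
adjacent to a region which touches the boundary of the Heegaard surface.

\medskip\noindent
{\bf Injectivity:} The curves $\beta^1$ meet only $\alpha^1$, and the curves
$\alpha^2$ meet only $\beta^2$. Since both diagrams are balanced, every
generator has the form $x_1\times x_2\times y$. Here $x_i$ is a generator for
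$N_i$, and $y$ consists of points of $\alpha'\cap\beta'$. Define its height
as the sum of the heights of the points of $y$. The generators of height $0$
span exactly the image of the chain map \eqref{ehandle} which defines $\Phi$.
We claim that the differential preserves height. This image is then a direct
summand of the complex, and so $\Phi$ is injective.

Consider a domain which contributes to the differential. Its multiplicities
are non-negative, and they vanish along the boundary of the Heegaard surface.
It has no corner on the arc $\beta'_k\cap\Sigma_1$, so the jump in
multiplicity across this arc is constant along the arc. The two fingers show
that the jump is both $\geq0$ and $\leq0$. Hence the domain has multiplicity
$0$ all along the left end of the strip. The same holds at the right end.

Within the strip and the bands, the domain is therefore a sum of squares of
the grid formed by the rays. A square may have its lowest corner at a point
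$\theta_k$. In each square, the two pairs of opposite corners have the same
sum of heights. It follows that the two generators joined by the domain have
the same height.
\end{proof}

\noindent
{\bf Proof of Lemma \ref{lfund}:} The first assertion follows from
Proposition \ref{pcanon}. It implies that the Seifert matrix of any minimal
genus Seifert surface $S'$ of $K$ has determinant $\pm r(K)$. By (S1) and
(S3), every summand of $V(M_{S'})$ has dimension at most $1$.

Let $S$ and $S'$ be as in Proposition \ref{pchange}, and suppose that $S$
satisfies \eqref{cinj}. Let $x$ run through a homogeneous basis of $V(N)$.
Each $\Phi(x)$ is homogeneous and non-zero, so
$$\eps_{S'}\Phi'(x)=\eps_S\Phi(x)=1.$$
The elements $\Phi'(x)$ form a homogeneous basis of $V(M_{S'})$, and so they
are all of its non-zero homogeneous elements. Thus $S'$ satisfies
\eqref{cinj}.

By a theorem of Scharlemann and Thompson \cite{st1}, any two minimal genus
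Seifert surfaces of $K$ are joined, up to isotopy, by a finite sequence of
such surfaces in which consecutive terms have disjoint interiors. Starting
from the surface of Proposition \ref{pcanon}, we obtain the lemma. \qed

\section{Twisting}
\label{stwist}

Let $C$ be a twisting circle for a knot $K$, with meridian $\mu$ and Seifert
longitude $\lambda$. Let $S$ be a Seifert surface of $K$ disjoint from $C$.
Denote by $M_j$ and $M_\lambda$ the results of surgery on $C\subset M_S$
along $\mu+j\lambda$ and $\lambda$, respectively. Then $M_j$ is the
complement of a Seifert surface $S_j$ of $K_j$, with $g(S_j)=g(S)$, while
$M_\lambda$ is contained in $S^1\times S^2$. Put
$$V_j=V(M_j),\qquad \eps_j=\eps_{S_j}.$$

Choose an admissible sutured multi-diagram
$(\Sigma,\alpha,\beta^0,\dots,\beta^n,\beta^\lambda)$ subordinate to $C$, in
which $(\Sigma,\alpha,\beta^i)$ presents $-M_i$. Thus $\beta^i$ consists of a
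curve $b_i$ in a fixed punctured torus, representing the surgery slope, and
of small translates of fixed curves outside that torus. Orient the $b_i$ so
that $[b_{j+1}]=[b_j]+[b_\lambda]$, and mark a point on each.

Let $R$ be a commutative ring of characteristic $2$, and choose a unit
$t_i\in R$ for each $i$, including $i=\lambda$. Count each holomorphic
polygon with the weight $\prod_i t_i^{m_i}$, where $m_i$ is the multiplicity
of its boundary at the marked point of $b_i$. Since $H_2(M_j)=0$, the weights
can be removed from the complex of $(\alpha,\beta^j)$ by rescaling the
generators. Its homology is therefore $V_j\otimes R$. Denote the weighted
homology of $(\alpha,\beta^\lambda)$ by $U$. Counting triangles with one
corner at the top generator gives maps
$$f_j:V_j\otimes R\to V_{j+1}\otimes R,\qquad e_j:V_j\otimes R\to U.$$
Note that $U$ depends only on $t_\lambda$, and $e_j$ only on $t_j$ and
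$t_\lambda$.

In the proof of the surgery exact triangle \cite{os1}, the product of the top
generators of $(\beta^j,\beta^{j+1})$ and $(\beta^{j+1},\beta^\lambda)$ is
given by exactly two triangles in the punctured torus. Their difference has
boundary $\pm(b_j+b_\lambda-b_{j+1})$. With weights, associativity therefore
gives
\begin{equation}
\label{etwo}
e_{j+1}f_j=m\cdot(1+t_jt_\lambda t_{j+1}^{-1})\cdot e_j,
\end{equation}
where $m$ is a monomial. If $t_{j+1}=t_jt_\lambda$, the two triangles cancel,
and there is an exact sequence
\begin{equation}
\label{etri}
\cdots\to V_j\otimes R\xrightarrow{\ f_j\ }V_{j+1}\otimes R
\xrightarrow{\ e_{j+1}\ }U\to V_j\otimes R\to\cdots.
\end{equation}
This is the twisted exact triangle of Ai and Peters \cite[Theorem 3.1]{ap},
in the sutured setting of \cite{gw}. The untwisted proof applies without
change. Indeed, under the relation, the weight of a polygon with all of its
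sides on these three $\beta$-systems depends only on its corners, so the
model computations are the same up to units.

Our first lemma compares two choices of the weights, in the manner of
\cite{kk}.

\begin{lemma}
\label{lconvex}
The difference $\dim V_{j+1}-\dim V_j$ is a non-decreasing function of $j$.
\end{lemma}

\begin{proof}
Let $R$ be a field of rational functions over $\F_2$ in three variables. When
$t_j$ and $t_\lambda$ are algebraically independent, the numbers
$\rho_j=\rank e_j$ and $\dim U$ do not depend on their values, since rank is
preserved by field extensions.

First take $t_j$, $t_{j+1}$ and $t_\lambda$ algebraically independent. The
coefficient in \eqref{etwo} is then non-zero, so $\rho_j\leq\rho_{j+1}$. Next
keep $t_{j+1}$ and $t_\lambda$, and put $t_j=t_{j+1}t_\lambda^{-1}$. Then
\eqref{etri} gives
$$\dim V_{j+1}-\dim V_j=2\rho_{j+1}-\dim U.$$
The two statements together prove the lemma.
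\end{proof}

We will need the following form of the detection of spheres. A class
$\zeta\in H_1(N,\partial N)$ acts on $V(N)$ by an operator $X$ with $X^2=0$
\cite{ni2}. Wang \cite{wang2}, building on work of Ni, Alishahi--Lipshitz and
Lipshitz--Sarkar, proved:
\begin{enumerate}
\item[(S4)] If $V(N)$ is a non-zero free module over $\F_2[X]/X^2$, then $N$
contains an embedded sphere whose intersection number with $\zeta$ is odd.
\end{enumerate}

\begin{lemma}
\label{lfirst}
Suppose that $V_0\neq0$ and that $S$ satisfies \eqref{cinj}. Then
$\dim V_1\geq\dim V_0$. If equality holds, then $M_\lambda$ contains a
non-separating sphere.
\end{lemma}

\begin{proof}
Let $W$ be the cobordism from $-M_0$ to $-M_1$ given by a $2$-handle attached
along $C$ with framing $-1$. Let $\overline W$ be the cobordism given by the
same handle attached to the ball $-B\supset-M_0$. Since $C$ is an unknot,
$\overline W$ is the blow-up of a product. Index its $\Spinc$ structures by
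the odd integers $k$, the values of $c_1$ on the exceptional sphere. By the
blow-up formula \cite{os2}, the corresponding map $\F_2\to\F_2$ is non-zero
exactly when $k=\pm1$.

Since $H_2(M_0)=0$, the relative $\Spinc$ structures on $W$ which restrict to
a given structure $s$ on $M_0$ form a torsor over the infinite cyclic group
generated by the dual of the cocore. Extension over the contact handles which
define $\eps_0$ maps this torsor bijectively to the set of $\Spinc$
structures on $\overline W$. Let $\fs(s,k)$ be the element of index $k$, and
let $\phi_k(s)$ be its restriction to $M_1$. The same reasoning applies from
the other end of $W$, so each $\phi_k$ is a bijection. Moreover,
\begin{equation}
\label{eshift}
\phi_{k+2}(s)=\phi_k(s)+[C'],
\end{equation}
where $C'\subset M_1$ is the suitably oriented core of the surgery.

Let $F_k:V_0\to V_1$ be the unweighted triangle map which, on the summand
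$s$, counts the triangles in the class $\fs(s,k)$. It takes the summand $s$
to the summand $\phi_k(s)$. Gluing maps commute with such $2$-handle maps,
one $\Spinc$ structure at a time \cite{j3,jz}. (In terms of \eqref{ehandle},
a triangle starting at $x\times\theta$ is the union of a triangle starting at
$x$ and a small triangle in the band.) Hence
\begin{equation}
\label{eblow}
\eps_1F_{\pm1}=\eps_0,\qquad \eps_1F_k=0\quad\text{for }|k|>1.
\end{equation}
By \eqref{cinj}, the maps $F_{\pm1}$ are injective on each summand. They send
different summands to different summands, so they are injective. This proves
the inequality.

Suppose now that $\dim V_1=\dim V_0=d$. Then $F_1$ and $F_{-1}$ are both
isomorphisms. By \eqref{eshift}, the support of $V_1$, a finite non-empty
set, is invariant under translation by $[C']$. Since $H_1(M_1)$ is free, we
get $[C']=0$, and so $\phi_1=\phi_{-1}$. Also, every non-zero homogeneous
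element of $V_1$ is the image under $F_1$ of a homogeneous element, so
$\eps_1$ takes the value $1$ on it. Therefore \eqref{eblow} implies
$$F_1=F_{-1},\qquad F_k=0\quad\text{for }|k|>1.$$

Take $R=\F_2[t,t^{-1}]$, with $t_0=1$ and $t_1=t_\lambda=t$. Since $[C']=0$,
the group $H_2(W)$ is generated by the cocore, capped off in $M_1$. It is
represented by a triply periodic domain whose boundary contains $b_1$ with
multiplicity $\pm1$. The classes $\fs(s,1)$ and $\fs(s,-1)$ differ by this
domain, so their weights differ by the factor $t^{\pm1}$. Thus, on each
summand and up to a power of $t$,
$$f_0=(1+t)F_1.$$
Now \eqref{etri} gives
\begin{equation}
\label{evanish}
U\cong\bigl(R/(1+t)\bigr)^d.
\end{equation}

The ring $R$ is a principal ideal domain. So by \eqref{evanish}, the weighted
complex of $M_\lambda$ is the direct sum of a contractible complex and $d$
copies of $R\xrightarrow{1+t}R$. Modulo $(1+t)^2$ we have
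$t^m=1+m(1+t)$, so its differential is $\partial+(1+t)X$. Here $\partial$ is
the unweighted differential, and $X$ is the chain map which defines the
action of the core of the surgery in $M_\lambda$. It follows that
$V(M_\lambda)$ is free of rank $d>0$ over $\F_2[X]/X^2$. The sphere given by
(S4) has odd intersection number with a closed curve, so it does not
separate.
\end{proof}

\noindent
{\bf Comment:} At $t=1$, the map $f_0$ in the last part of the proof is zero.
For a generic weight, it is an isomorphism, and $U$ vanishes. This is the
counterpart of the vanishing for split links in \cite{kk}. When $C$ encircles
a crossing, the sphere corresponds to a splitting of the oriented resolution.

\begin{lemma}
\label{lhandle}
If $M_S$ is a handlebody and $M_\lambda$ is reducible, then $C$ is trivial.
\end{lemma}

\begin{proof}
We use the following consequence of a theorem of Scharlemann \cite{schar}.
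Let $J$ be a knot in a handlebody of positive genus, whose exterior is
irreducible and in whose exterior the boundary of the handlebody is
incompressible. If a surgery on $J$ is reducible, then $J$ is cabled and the
slope is that of the cabling annulus. In particular, the surgered manifold
has a lens space summand with non-trivial finite fundamental group.

Suppose that $C$ does not lie in a ball in $M_S$. Cut $M_S$ along compressing
disks disjoint from $C$ for as long as possible, each time keeping the piece
which contains $C$. We obtain a handlebody of positive genus in which $C$
satisfies the hypotheses above. The manifold $M_\lambda$ is recovered from
the $\lambda$-surgery in this handlebody by attaching $1$-handles, so that
surgery is reducible. Hence $M_\lambda$ contains a punctured lens space. This
is impossible, since $M_\lambda\subset S^1\times S^2$.

So $C$ lies in a ball disjoint from $K$. Being an unknot, it bounds a disk in
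that ball.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{tmain}:} Assume that $g(K_n)\leq g(K)$. Since $C$
is non-trivial, the exterior of $K\cup C$ is irreducible. Let $S$ have least
genus among the Seifert surfaces of $K$ disjoint from $C$. By a theorem of
Gabai \cite[Corollary 2.4]{gabai}, $S$ remains norm minimizing after filling
along $C$, for all slopes with at most one exception. Hence
$$g(S)=\max(g(K),g(K_n))=g(K).$$

By Lemma \ref{lfund}, the surface $S$ satisfies \eqref{cinj}. Ozawa
\cite{ozawa} proved that the complement of every incompressible Seifert
surface of a positive knot is a handlebody. So $M_\lambda$ is irreducible by
Lemma \ref{lhandle}, and Lemma \ref{lfirst} gives $\dim V_1\geq\dim V_0+1$.
By Lemma \ref{lconvex},
$$\dim V_n\geq\dim V_0+n=r(K)+n.$$
In particular, $V_n\neq0$. By (S1), $g(K_n)=g(S_n)=g(K)$ and
$r(K_n)=\dim V_n$. \qed

\medskip\noindent
{\bf Proof of Corollary \ref{cmain}:} The core of the surgery is a
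non-trivial twisting circle for $K_n$, and twisting along it with order $-n$
gives back $K$. So if both knots are positive, we may assume $n\geq1$. Now
apply Theorem \ref{tmain} and the first assertion of Lemma \ref{lfund}. A
knot isotopic to $K$, with either orientation, is positive and has the same
Alexander polynomial, which gives the last statement. \qed

\section{A few examples}
\label{scomp}

We begin with the simplest instance of the Fundamental Lemma. Let $G$ be a
cycle of length $2k$, so that $S_G$ is an unknotted annulus with $k$ full
twists. Then $\widehat G$ is the complete bipartite graph on $2$ and $k$
vertices. The weights \eqref{eweight} are the $k$ monomials
$u_1^iu_2^{k+1-i}$, $1\leq i\leq k$. They correspond to the $k$ oriented
Legendrian unknots with Thurston--Bennequin number $-k$.

The next example shows that the inequality of Theorem \ref{tmain} is sharp.
It also gives knots to which the theorems of \cite{kalf} and \cite{lee} do
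not apply. Take the standard positive $3$-braid diagram of the torus knot
$J=T(3,7)$, and let $C$ encircle one band of its Seifert surface.

\begin{proposition}
For $n\geq0$, the knot $J_n$ is positive, has genus $6$, and satisfies
$r(J_n)=n+1$. For $n\geq1$, it is not fibered, and its branched double cover
is not an $L$-space.
\end{proposition}

\begin{proof}
The Seifert surface of $J$ is a Murasugi sum of two copies of $S_G$, where
$G$ has two vertices and seven edges. Here $\widehat G$ is a tree, so
$h(G)=1$. Twisting replaces one edge of one copy by a path of length $2n+1$.
This gives a positive diagram whose Seifert surface still has genus $6$.

The new graph has $n$ more black vertices, each adjacent to the same two
faces $f_1$ and $f_2$. The pair $(d_T(f_1),d_T(f_2))$ can be any pair of
positive integers with sum $n+2$, and the other faces have valence $1$. Hence
$r(J_n)=n+1$. The Alexander polynomial is not monic for $n\geq1$, so $J_n$ is
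then not fibered.

The symmetrized Seifert form of $J$ has rank $12$ and signature $\pm8$.
Twisting changes it by a form of rank $1$, so it remains indefinite. By
\cite{bbg}, the branched double cover is not an $L$-space.
\end{proof}

\noindent
{\bf Comment:} Wang \cite{wang1} showed that twisting the band in a band sum
of a split link does not change knot Floer homology. Theorem \ref{tmain}
therefore implies that a positive knot is not a non-trivial band sum. This
consequence is not new: it is a theorem of Boninger \cite{bon2}.

\medskip\noindent
{\bf Concluding remarks:} Theorem \ref{tmain} does not extend as stated to
all knots. Two twists in the negative Hopf band of the figure eight knot
produce the positive trefoil, which has the same values of $g$ and $r$. The
proof uses positivity only through two properties of minimal genus Seifert
surfaces: they satisfy \eqref{cinj}, and their complements are handlebodies.
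We do not know whether the method can be adapted to prove the cosmetic
crossing conjecture for all homogeneous knots, or for all strongly
quasipositive knots.

\end{document}
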